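\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Allen--Cahn systems with anisotropic elasticity:\\
clearing-out in the plane and its failure in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bounded critical points of vector-valued Allen--Cahn energies whose
gradient term is a general positive definite quadratic form. In the plane,
clearing-out holds and the energy concentrates on a rectifiable set, for every
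such form. In each dimension $d\ge3$ both statements fail for suitable potentials
and forms arbitrarily close to the Dirichlet one: the energy can converge to a
multiple of Lebesgue measure. The energy identity for harmonic maps in dimension
three fails under the same perturbations.
\end{abstract}

\section{Introduction}

The diffuse interface energy of an order parameter $u:\Omega\subset\R^d\to\R^m$ is
\begin{equation}\label{energy}
E_\varepsilon(u;\Omega)=\int_\Omega e_\varepsilon(u)\,dx,\qquad
e_\varepsilon(u)=\frac\varepsilon2Q(\nabla u)+\frac1\varepsilon F(u).
\end{equation}
Here $Q(p)=A^{\alpha\beta}_{ij}p^i_\alpha p^j_\beta$ is a positive definite
quadratic form with constant coefficients
$A^{\alpha\beta}_{ij}=A^{\beta\alpha}_{ji}$, and repeated indices are summed.
A \emph{potential} is a smooth function $F\ge0$ whose zero set $\Sigma$ is finite
and nonempty, with $\nabla^2F>0$ on $\Sigma$. The points of $\Sigma$ are the wells.
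Critical points of \eqref{energy} solve
\begin{equation}\label{AC}
\varepsilon^2A^{\alpha\beta}_{ij}\partial_\alpha\partial_\beta u^j=F_{u^i}(u),
\qquad 1\le i\le m.
\end{equation}
For $Q(p)=|p|^2$ this is the Allen--Cahn system $\varepsilon^2\Delta u=\nabla F(u)$.

For the scalar equation, the energy of critical points concentrates on a
rectifiable hypersurface as $\varepsilon\to0$; see Hutchinson--Tonegawa \cite{HT},
and Ilmanen \cite{Il} for the flow. A basic step is \emph{clearing-out}: if
$r^{1-d}E_\varepsilon(u;B_r)$ is small and $\varepsilon\le r$, then $u$ is close to
a well on $B_{r/2}$. It comes from a monotonicity formula based on Modica's
inequality \cite{Mo}. For systems that inequality is false in general \cite{Sm},
although $r^{2-d}E_\varepsilon(u;B_r)$ is still monotone when $Q(p)=|p|^2$
\cite{Al}. For this $Q$, Bethuel \cite{Be} proved clearing-out and rectifiability
for systems in the plane. When $m\ge2$, a general $Q$ cannot be reduced to $|p|^2$
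by changing variables, and the usual maximum principle and monotonicity arguments
are lost. For related energies with anisotropic elasticity there are results based
on minimality or energy comparison; see Contreras--Lamy \cite{CL} and
Lin--Wang--Zhang \cite{LWZ}.

We ask whether clearing-out and rectifiability hold for arbitrary critical points
when $Q$ is anisotropic, or at least when $Q$ is close to $|p|^2$. The answer is yes
for $d=2$ and no for $d\ge3$.

\begin{Theorem}\label{thm:clear}
Let $d\ge2$, and fix $Q$, $F$ and $M,\kappa>0$. There are $\eta,c,C>0$ with the
following properties.

\noindent{\rm(i)} If $u$ solves \eqref{AC} in $B_r$, $|u|\le M$,
$\varepsilon\le r$ and
\begin{equation}\label{small}
E_\varepsilon(u;B_r)\le\eta\,\varepsilon^{d-2}r,
\end{equation}
then $\dist(u,\Sigma)\le\kappa$ on $B_{r/2}$ and
$E_\varepsilon(u;B_{r/4})\le Ce^{-cr/\varepsilon}E_\varepsilon(u;B_r)$.

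\noindent{\rm(ii)} Let $d=2$. Let $u_k$ solve \eqref{AC} in $\Omega$ with
$\varepsilon_k\to0$ and $|u_k|\le M$, and suppose that
$e_{\varepsilon_k}(u_k)dx\rightharpoonup\mu$ as Radon measures. Then
$\Gamma=\operatorname{supp}\mu$ is countably $1$-rectifiable, and
$\mu=\theta\,\cH^1|_\Gamma$ with $\theta\ge\eta/2$.
\end{Theorem}

For $d=2$, part (i) is clearing-out. For $d\ge3$ the condition \eqref{small} is much
stronger than the usual one, and the next theorem shows that its scaling is optimal
when $d=3$. Take $m=6$. Write $u=(a,b)\in\R^3\times\R^3$, with $a=(a',a_3)$ and
$b=(b',b_3)$ in $\C\times\R$. A dot always denotes the real inner product. For
$0<\delta<1$ put
\begin{equation}\label{Qd}
Q_\delta(\nabla u)=|\nabla u|^2+2\delta\,\partial_3a'\cdot\partial_1b',
\end{equation}
so that $(1-\delta)|p|^2\le Q_\delta(p)\le(1+\delta)|p|^2$. Let $\sigma=(e_3,e_3)$.

\begin{Theorem}\label{thm:fail}
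Let $d\ge3$, $0<\delta<1$, $Q=Q_\delta$ and $N\ge1$. There are a potential $F$ with
exactly $N$ wells, one of which is $\sigma$, and a constant $M$ such that the
following hold.

\noindent{\rm(i)} For every $\varepsilon>0$ there is a solution $u$ of \eqref{AC}
in $\R^d$ with $|u|\le M$,
\[
\dist(u(0),\Sigma)\ge1,\qquad
E_\varepsilon(u;B_r)\le C(d)\,\varepsilon r^{d-2}\quad\text{for all }r>0.
\]
{\rm(ii)} There are solutions $u_k$ of \eqref{AC} in $\R^d$, with
$\varepsilon_k\to0$ and $|u_k|\le M$, such that $u_k\to\sigma$ in $L^2_{\rm loc}$ and
\[
e_{\varepsilon_k}(u_k)\,dx\rightharpoonup c_0\,dx\qquad\text{for a constant }c_0>0.
\]
Every point of $\R^d$ lies within $\sqrt{\varepsilon_k}$ of the set
$\{\dist(u_k,\Sigma)\ge1\}$.
\end{Theorem}

The construction also applies to manifold-valued maps. The defect measure of a
sequence of stationary harmonic maps is carried by a rectifiable set of codimension
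two \cite{Lin}. Its density is a sum of energies of harmonic spheres, by
Lin--Rivi\`ere \cite{LR} for sphere targets and Naber--Valtorta \cite{NV} in general.
On maps independent of $x_3$, $Q_\delta$ is the Dirichlet form. So for the target
$S^2\times S^2$, the bubbles transverse to the $x_3$-axis are harmonic spheres, and
their energies $\frac12\int|\nabla u|^2$ are multiples of $4\pi$. The next theorem
therefore rules out an energy identity for $Q_\delta$.

\begin{Theorem}\label{thm:identity}
For every $0<\delta<1$ there are smooth critical points
$u_k:\R^3\to S^2\times S^2$ of $\int Q_\delta(\nabla u)$ such that
$u_k\rightharpoonup\sigma$ in $H^1_{\rm loc}$ and
\[
\tfrac12Q_\delta(\nabla u_k)\,dx\rightharpoonup\theta\,\cH^1|_{\{x_1=x_2=0\}}
\qquad\text{with}\quad 4\pi<\theta<8\pi .
\]
\end{Theorem}

\begin{Remark}
Theorem \ref{thm:clear} extends the clearing-out and rectifiability results of
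\cite{Be} to every $Q$, for bounded solutions. As in \cite{Be}, the proof combines the
Pohozaev identity with a bound of the energy by its potential part. In Theorem
\ref{thm:fail} the potential depends on $\delta$, and the solutions approach only the
well $\sigma$. That theorem makes no assertion about $\delta=0$.

The solutions are filaments that rotate in the target along their axis, a spatial
version of the ansatz for $Q$-balls \cite{Co}. The rotation turns the mixed term in
\eqref{Qd} into a first order term on the cross-section. This term prevents the
collapse of a pair of bubbles, just as the Dzyaloshinskii--Moriya term stabilizes a
skyrmion in Melcher's work \cite{Me}, whose variational strategy we adapt.
\end{Remark}

Section 2 contains the proof of Theorem \ref{thm:clear}. In Section 3 we construct the
filaments and prove Theorems \ref{thm:fail} and \ref{thm:identity}.

\section{Clearing-out and rectifiability}

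By scaling we take $\varepsilon=1$ and write $e=e_1(u)$. Condition \eqref{small}
becomes $\int_{B_R}e\le\eta R$, where $R=r/\varepsilon\ge1$. In this section $u$ is a
solution in an open set $\Omega$ with $|u|\le M$, and constants depend on $d,Q,F,M$.

Fix $\kappa_0>0$ so small that the closed balls of radius $\kappa_0$ about the wells
are disjoint, and that on the ball about each $y_0\in\Sigma$ both $F(y)$ and
$\nabla F(y)\cdot(y-y_0)$ are comparable to $|y-y_0|^2$.

\subsection{A priori estimates}

\begin{Lemma}[Control by the potential]\label{lem:pot}
{\rm(a)} For each $\kappa>0$ there is $c(\kappa)>0$ such that, if
$B_{1/2}(x)\subset\Omega$ and $\dist(u(x),\Sigma)\ge\kappa$, then
$\int_{B_{1/2}(x)}F(u)\ge c(\kappa)$.

\noindent{\rm(b)} If $B_2(x)\subset\Omega$, then $e(x)\le C\int_{B_2(x)}F(u)$.
\end{Lemma}
{\it Proof:} The right side of \eqref{AC} is bounded. Interior estimates for elliptic
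systems with constant coefficients give $|\nabla u|\le C$ on $B_{1/4}(x)$, and (a)
follows.

For (b), suppose first that $\dist(u,\Sigma)\ge\kappa_0$ somewhere in $B_1(x)$. Then
$\int_{B_2(x)}F(u)\ge c(\kappa_0)$, while $e(x)\le C$. Otherwise $u$ stays within
$\kappa_0$ of one well $y_0$ on $B_1(x)$, and the right side of \eqref{AC} is bounded
there by $C|u-y_0|$. Iterating the interior $W^{2,p}$ estimates gives
\[
|u(x)-y_0|^2+|\nabla u(x)|^2\le C\int_{B_1(x)}|u-y_0|^2\le C\int_{B_1(x)}F(u).
\]
This proves (b). \qed

\begin{Lemma}[Decay near a well]\label{lem:decay}
Let $S$ be a bounded set and $S_t=\{x:\dist(x,S)<t\}$. Let $\ell\ge1$ be an integer
with $\overline{S_\ell}\subset\Omega$. If $|u-y_0|\le\kappa_0$ on $S_\ell$ for some
$y_0\in\Sigma$, then
\[
\int_{S_1}e\le Ce^{-c\ell}\int_{S_\ell}e .
\]
\end{Lemma}
{\it Proof:} For $1\le k<\ell$ let $\zeta$ be a $1$-Lipschitz cut-off which is $1$ on
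$S_k$ and $0$ outside $S_{k+1}$. Testing \eqref{AC} with $\zeta^2(u-y_0)$ gives
\[
\int_{S_k}e\le C\int|\nabla\zeta|^2|u-y_0|^2\le C\int_{S_{k+1}\setminus S_k}e .
\]
Hence $\int_{S_k}e\le\frac C{C+1}\int_{S_{k+1}}e$, and we iterate. \qed

The stress tensor
$T_{\alpha\beta}=e\,\delta_{\alpha\beta}
-A^{\beta\gamma}_{ij}\partial_\alpha u^i\partial_\gamma u^j$ satisfies
\begin{equation}\label{stress}
\partial_\beta T_{\alpha\beta}=0,\qquad |T|\le Ce,\qquad
\operatorname{tr}T=\frac{d-2}2Q(\nabla u)+dF(u)\ge2F(u).
\end{equation}
Multiplying the first identity by $x_\alpha$ and integrating, we get
\begin{equation}\label{poh}
\int_{B_t}F(u)\le Ct\int_{\partial B_t}e
\end{equation}
for every ball $B_t$, with any center, whose closure lies in $\Omega$.

\begin{Lemma}[Propagation of smallness]\label{lem:prop}
Put $\Theta(\rho)=\rho^{-1}\int_{B_\rho(x)}e$. There are $\eta_0>0$ and $R_0\ge8$ such
that, if $B_\rho(x)\subset\Omega$, $\rho\ge R_0$ and $\Theta(\rho)\le\eta_0$, then
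$\Theta(\rho/4)\le\Theta(\rho)$.
\end{Lemma}
{\it Proof:} Let $\ell$ be a large integer, and set $R_0=4(\ell+1)$. The annulus
$B_\rho(x)\setminus B_{\rho/2}(x)$ contains at least $\rho/(8(\ell+1))$ disjoint
concentric shells of width $2(\ell+1)$. So there is a sphere $S$ centered at $x$ such
that $S_{\ell+1}$ lies in the annulus and
\[
\int_{S_{\ell+1}}e\le8(\ell+1)\Theta(\rho).
\]
Take $\eta_0$ with $8(\ell+1)\eta_0<c(\kappa_0)$. By Lemma \ref{lem:pot}(a),
$\dist(u,\Sigma)<\kappa_0$ on $S_\ell$. This set is connected, so Lemma
\ref{lem:decay} applies. It yields a radius $t\in(\rho/2,\rho)$ with
$\int_{\partial B_t(x)}e\le C\ell e^{-c\ell}\Theta(\rho)$. By Lemma \ref{lem:pot}(b)
and \eqref{poh},
\[
\int_{B_{\rho/4}(x)}e\le C\int_{B_{\rho/2}(x)}F(u)
\le C\rho\,\ell e^{-c\ell}\,\Theta(\rho).
\]
The constants do not depend on $\ell$, so it suffices to fix $\ell$ large. \qed

\subsection{Proof of Theorem \ref{thm:clear}}

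(i) We may assume $\kappa\le\kappa_0$. Choose $\eta$ with $2\eta\le\eta_0$ and
$2\eta R_0<c(\kappa)$. For $x\in B_{R/2}$ we have $\Theta(R/2)\le2\eta$. Applying Lemma
\ref{lem:prop} as many times as possible, we find $\rho\in[1/2,R_0)$ with
$\Theta(\rho)\le2\eta$. Then $\dist(u(x),\Sigma)<\kappa$ by Lemma \ref{lem:pot}(a).
The exponential bound is trivial for $R<4$. For $R\ge4$ it follows from Lemma
\ref{lem:decay} with $S=B_{R/4}$ and $\ell=\lfloor R/4\rfloor$.

(ii) If $\overline{B_r(x)}\subset\Omega$ and $\mu(\overline{B_r(x)})<\eta r$, then (i)
gives $\mu(B_{r/4}(x))=0$. So the lower one-dimensional density of $\mu$ is at least
$\eta/2$ at every point of $\Gamma$. By \cite[Theorem 2.56]{AFP},
\begin{equation}\label{lower}
\mu\ge\tfrac\eta2\,\cH^1|_\Gamma .
\end{equation}
In particular $\Gamma$ has locally finite length.

Along a subsequence, the rescaled stress tensors converge to a matrix of measures
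$\mathbf T$ with divergence-free rows. By \eqref{stress} and the rescaled Lemma
\ref{lem:pot}(b),
\[
|\mathbf T|\le C\mu,\qquad \mu\le C\operatorname{tr}\mathbf T .
\]
In any disc, each row of $\mathbf T$ is the rotated gradient of a function in
$BV_{\rm loc}$. This gradient is carried by $\Gamma$. Its absolutely continuous and
Cantor parts vanish on sets of $\sigma$-finite length \cite[Proposition 3.92]{AFP}, so
only the jump part remains. Thus $|\mathbf T|$, and hence $\mu$, is absolutely
continuous with respect to $\cH^1$ restricted to a countably rectifiable set. By
\eqref{lower} this set contains $\cH^1$-almost all of $\Gamma$, and the density of
$\mu$ is at least $\eta/2$. \qed

\section{Twisted filaments in dimension $d\ge3$}

Fix $0<\delta<1$. To a map $v=(a,b):\R^2\to\R^6$ we associate the map
\begin{equation}\label{twist}
u(x)=\big(e^{ix_3}a',\,a_3,\,e^{ix_3}b',\,b_3\big),\qquad x\in\R^d,
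\end{equation}
where $a,b$ are evaluated at $(x_1,x_2)$. For $h\in\{0,1\}$ define
\[
j_h(v)=\frac12|\nabla v|^2+\frac12\big(|a'|^2+|b'|^2\big)
+\delta\,(ia')\cdot\partial_1b'+\frac h2|v-\sigma|^2 .
\]
Then $j_0(v)=\frac12Q_\delta(\nabla u)$. The density $j_h$ is a quadratic form in
$(v-\sigma,\nabla v)$, and
\begin{equation}\label{coerc}
j_h(v)\ge\frac{1-\delta}2\big(|\nabla v|^2+|a'|^2+|b'|^2\big)+\frac h2|v-\sigma|^2 .
\end{equation}
For $v\in\sigma+H^1(\R^2;\R^6)$ let $J_h(v)=\int_{\R^2}j_h(v)$. Set
\[
X=\{v\in\sigma+H^1:\ |a|=|b|=1\text{ a.e.}\},\qquad
X_*=\{v\in X:\ \deg a\ne0,\ \deg b\ne0\},
\]
where $\deg a=\frac1{4\pi}\int_{\R^2}\omega(a)$ and
$\omega(a)=a\cdot(\partial_1a\times\partial_2a)$. Let $I_h=\inf_{X_*}J_h$.

To remove the constraint we use
\[
P(v)=\tfrac14(1-|a|^2)^2+\tfrac14(1-|b|^2)^2,\qquad
F_\Lambda(v)=\tfrac12|v-\sigma|^2+\Lambda P(v).
\]
For $v\in H^1_{\rm loc}(\R^2;\R^6)$ which is $L$-periodic in both variables, put
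\[
J_{\Lambda,L}(v)=\int_{D_L}\big(j_1(v)+\Lambda P(v)\big),\qquad D_L=(-L/2,L/2)^2 .
\]
Two propositions carry the construction.

\begin{Proposition}\label{prop:min}
For $h\in\{0,1\}$ we have $4\pi<I_h<8\pi$, and $I_h$ is attained. If $h=1$, every
minimizing sequence has a subsequence which, after translations, converges strongly
in $\sigma+H^1$ to a minimizer.
\end{Proposition}

\begin{Proposition}\label{prop:per}
There are $\Lambda_0,L_0\ge2$ such that, for all $\Lambda\ge\Lambda_0$ and $L\ge L_0$,
the functional $J_{\Lambda,L}$ has a critical point $v$ with
\[
4\pi\le J_{\Lambda,L}(v)\le8\pi,\qquad \|v-\sigma\|_{L^\infty}\ge1 .
\]
\end{Proposition}

We first deduce the theorems from them.

\medskip
\noindent{\bf Proof of Theorem \ref{thm:fail}.} Fix $\Lambda=\Lambda_0$, and let $v^L$
be given by Proposition \ref{prop:per}. It solves
\begin{equation}\label{EL}
\begin{aligned}
-\Delta a'+2a'-i\delta\,\partial_1b'+\Lambda(|a|^2-1)a'&=0,\\
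-\Delta a_3+a_3-1+\Lambda(|a|^2-1)a_3&=0,
\end{aligned}
\end{equation}
and the same equations with $a$ and $b$ exchanged. By \eqref{coerc}, the $H^1$ norms of
$v^L$ on unit discs are bounded independently of $L$. So $\Delta v^L$ is bounded in
$L^2$ on these discs. Elliptic estimates then bound $v^L$ and each of its derivatives,
uniformly in $L$. Let $M\ge|\sigma|$ be a bound for $|v^L|$. After a translation,
$|v^L(0)-\sigma|\ge1$.

The only zero of $F_\Lambda$ is $\sigma$, and it is nondegenerate. Multiply $F_\Lambda$
by a smooth nonnegative function which equals $1$ on $\{|y|\le M+1\}$ and near
infinity, and has exactly $N-1$ zeros, all nondegenerate. Call the result $F$.

Let $u^L$ be the map \eqref{twist} associated with $v^L$. Its first complex component
$U=e^{ix_3}a'$ and its second $V=e^{ix_3}b'$ satisfy, by \eqref{EL},
\[
\Delta U+\delta\,\partial_1\partial_3V=U+\Lambda(|a|^2-1)U,\qquad
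\Delta V+\delta\,\partial_1\partial_3U=V+\Lambda(|b|^2-1)V .
\]
Together with the equations for $a_3,b_3$, this is \eqref{AC} with $\varepsilon=1$.
Moreover
\[
e_1(u^L)=j_1(v^L)+\Lambda P(v^L),\qquad |u^L-\sigma|=|v^L-\sigma| .
\]

(i) Along a sequence $L\to\infty$, the maps $v^L$ converge in $C^2_{\rm loc}$ to a
solution $v$ of \eqref{EL}. It satisfies $|v(0)-\sigma|\ge1$ and, by Fatou's lemma,
$\int_{\R^2}(j_1(v)+\Lambda P(v))\le8\pi$. The associated map $u$ has
$E_1(u;B_R)\le8\pi(2R)^{d-2}$. Thus $u(\cdot/\varepsilon)$ has the required properties.

(ii) Choose $L_k\to\infty$ with $J_{\Lambda,L_k}(v^{L_k})\to c_0\in[4\pi,8\pi]$. Put
$\varepsilon_k=L_k^{-2}$ and $u_k=u^{L_k}(\cdot/\varepsilon_k)$. The nonnegative
function $e_{\varepsilon_k}(u_k)$ depends only on $(x_1,x_2)$ and has period
$\varepsilon_kL_k=\sqrt{\varepsilon_k}$ in both variables. Its mean is
\[
\frac{J_{\Lambda,L_k}(v^{L_k})}{\varepsilon_kL_k^2}\longrightarrow c_0 .
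\]
Hence $e_{\varepsilon_k}(u_k)dx\rightharpoonup c_0\,dx$. By \eqref{coerc}, the mean of
$|u_k-\sigma|^2$ is at most $16\pi\varepsilon_k$. Finally, $\dist(u_k,\Sigma)\ge1$
whenever $(x_1,x_2)\in\sqrt{\varepsilon_k}\,\mathbb Z^2$. \qed

\noindent{\bf Proof of Theorem \ref{thm:identity}.} Let $v=(a,b)$ attain $I_0$. Small
variations do not change the degrees. So
$(-\Delta a'+a'-i\delta\partial_1b',\,-\Delta a_3)$ is parallel to $a$ in the weak
sense, and likewise with $a,b$ exchanged. In particular
$\Delta a+|\nabla a|^2a\in L^2$. A planar $H^1$ map into $S^2$ with this property lies
in $W^{2,p}_{\rm loc}$ for all $p<2$ \cite{ST}. The same holds for $b$, and
bootstrapping shows that $v$ is smooth.

The substitution used above shows that the map $u$ in \eqref{twist} is a smooth
critical point of $\int Q_\delta(\nabla u)$ with values in $S^2\times S^2$. For
$u_k=u(k\,\cdot)$ we have
\[
\tfrac12Q_\delta(\nabla u_k)=k^2\,j_0(v)(kx_1,kx_2).
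\]
These densities converge to $I_0\,\cH^1$ on the $x_3$-axis, and $u_k\to\sigma$ in
$L^2_{\rm loc}$. Take $\theta=I_0$. \qed

\subsection{The degree and two energy bounds}

We use the following known facts about maps $a:\R^2\to S^2$ with $a-e_3\in H^1$.

\begin{itemize}
\item[(D1)] Smooth maps equal to $e_3$ outside a compact set are dense in this class
\cite{SU,BC}. The degree is an integer and is continuous in $H^1$. Also
$|\omega(a)|\le\frac12|\nabla a|^2$, so $\frac12\|\nabla a\|_2^2\ge4\pi|\deg a|$.
\item[(D2)] If $a_n\rightharpoonup a$ in $e_3+H^1$, then along a subsequence
\[
\omega(a_n)\,dx\rightharpoonup\omega(a)\,dx+4\pi\sum_kd_k\,\delta_{x_k}
\]
locally as measures. The sum of Dirac masses is finite and $d_k\in\mathbb Z$
\cite[Appendix E]{BCL}.
\end{itemize}

If $a_n\rightharpoonup a$, we also have the inequality of Brezis--Coron \cite{BC},
\begin{equation}\label{split}
4\pi|\deg a_n-\deg a|\le\tfrac12\|\nabla(a_n-a)\|_2^2+o(1).
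\end{equation}
To see this, write $\nabla a_n=\nabla a+\nabla(a_n-a)$ in $\int\omega(a_n)$. The term
with two factors $\nabla a$ tends to $4\pi\deg a$ by dominated convergence. The mixed
terms tend to zero by weak convergence. The last term is at most
$\frac12\|\nabla(a_n-a)\|_2^2$ in absolute value.

\begin{Lemma}[The lower bound]\label{lem:low}
For every $v=(a,b)\in\sigma+H^1$,
\begin{equation}\label{low1}
J_h(v)\ge\tfrac12\|\nabla a\|_2^2+\tfrac{1-\delta}2\|\nabla b\|_2^2 .
\end{equation}
If $v\in X$ and $G\subset\R^2$ has finite measure, then
\begin{equation}\label{low2}
J_h(v)\ge\tfrac12\|\nabla a\|_2^2+\tfrac12\int_G|\nabla b|^2-|G|^{1/2}\|\nabla b\|_2 .
\end{equation}
Both bounds also hold with $a$ and $b$ exchanged.
\end{Lemma}
{\it Proof:} We have $j_h(v)\ge\frac12|\nabla a|^2+g$, where
\[
g=\tfrac12|\nabla b|^2+\tfrac12|a'|^2-\delta|a'||\nabla b|
\ge\tfrac{1-\delta}2|\nabla b|^2 .
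\]
This gives \eqref{low1}. If $|a'|\le1$, then also
$g\ge\frac12|\nabla b|^2-|\nabla b|$. Using this on $G$ and $g\ge0$ elsewhere gives
\eqref{low2}. Finally, integration by parts shows that
$\int(ia')\cdot\partial_1b'=\int(ib')\cdot\partial_1a'$, so $J_h(a,b)=J_h(b,a)$. \qed

\begin{Lemma}[Two bubbles bind]\label{lem:up}
We have $I_h<8\pi$.
\end{Lemma}
{\it Proof:} Let $W(z)=(2z,|z|^2-1)/(1+|z|^2)$ for $z\in\C=\R^2$. Then $|\deg W|=1$ and
$\frac12\int|\nabla W|^2=4\pi$. Since $|\nabla^k(W-e_3)|\le C_k(1+|z|)^{-1-k}$, the
function
\[
\phi(s)=\int_{\R^2}W'(z)\cdot\partial_1W'(z-s)\,dz,\qquad s\in\R,
\]
is well defined and $C^1$. Here $W'$ is the complex component of $W$. We have
$\phi(0)=0$ and $\frac{d\phi}{ds}(0)=\int|\partial_1W'|^2>0$. Fix $s$ with
$\phi(s)=-2c_1<0$.

Let $\zeta$ be a cut-off equal to $1$ on $B_1$ and supported in $B_2$. For large $R$,
let $W_R$ be $e_3+\zeta(\cdot/R)(W-e_3)$ normalized to unit length. Uniformly in $R$,
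\[
|W_R-e_3|\le C(1+|z|)^{-1},\qquad |\nabla W_R|\le C(1+|z|)^{-2}.
\]
Therefore $|\deg W_R|=1$ and
\[
\tfrac12\|\nabla W_R\|_2^2\le4\pi+CR^{-2},\qquad \|W_R-e_3\|_2^2\le C\log R .
\]
By dominated convergence, $\int W_R'(z)\cdot\partial_1W_R'(z-s)\,dz\le-c_1$ for large
$R$. For $\lambda>0$ take
\[
a(z)=W_R(z/\lambda),\qquad b(z)=(iW_R',W_{R,3})(z/\lambda-s).
\]
Then $v=(a,b)\in X_*$, and
\[
J_h(v)\le8\pi+CR^{-2}+C\lambda^2\log R-c_1\delta\lambda .
\]
With $\lambda=c_1\delta/(2C\log R)$ the right side is
$8\pi+CR^{-2}-c_1^2\delta^2/(4C\log R)$. This is less than $8\pi$ for large $R$. \qed

\subsection{Proof of Proposition \ref{prop:min}}

By \eqref{low1} and Lemma \ref{lem:up}, $4\pi(2-\delta)\le I_h<8\pi$. Let
$v_n=(a_n,b_n)$ be a minimizing sequence. By (D1), after changing $v_n$ by $o(1)$ in
$H^1$, we may assume that $v_n-\sigma\in C_c^\infty$. We may also assume that
$J_h(v_n)\le8\pi-2\gamma$ for some $\gamma\in(0,1)$.

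The sequence $v_n-\sigma$ is bounded in $H^1$. For $h=1$ this follows from
\eqref{coerc}. For $h=0$ we use in addition that a unit vector field satisfies
$|\nabla a_3|\le|a'||\nabla a|$, whence
\[
\|1-a_3\|_2\le C\|\nabla a_3\|_1\le C\|a'\|_2\|\nabla a\|_2 .
\]

{\bf Step 1. No bubble concentrates.} By \eqref{low2} and (D1), there is $g_0>0$ such
that
\begin{equation}\label{NC}
\tfrac12\int_G|\nabla a_n|^2\le4\pi-\gamma,\qquad
\tfrac12\int_G|\nabla b_n|^2\le4\pi-\gamma\qquad\text{whenever }|G|\le g_0 .
\end{equation}
So no Dirac mass can occur in (D2), for either component and any choice of
translations.

{\bf Step 2. A nonconstant limit.} Fix $t>0$ with $\pi t^2<\gamma$, and let
$G_n=\{|a_n-e_3|>t\}$. The map $a_n$ is surjective, since its degree is not zero. The
area formula gives
\[
\tfrac12\int_{G_n}|\nabla a_n|^2\ge\int_{G_n}|\omega(a_n)|\ge4\pi-\pi t^2 .
\]
By \eqref{NC}, $|G_n|>g_0$. Thus $\|v_n-\sigma\|_4$ is bounded below. A bounded sequence
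in $H^1(\R^2)$ whose $L^2$ norms on unit discs tend uniformly to zero tends to zero in
$L^4$ \cite[Lemma I.1]{Li}. Hence, after translations and along a subsequence,
$v_n\rightharpoonup v=(a,b)\in X$ with $v\not\equiv\sigma$. In particular $J_h(v)>0$.
We may assume that $|\nabla v_n|^2dx$ converges locally to a measure $\nu$.

{\bf Step 3. The degrees of $v$ are not both zero.} Suppose they are. We cut $v$ out of
$v_n$. Given a small $\tau>0$, choose $R\ge1$ with
$\|v-\sigma\|_{H^1(\R^2\setminus B_R)}^2\le\tau$. By Fubini's theorem and Fatou's lemma
there is $\rho\in(R,R+1)$ such that
\[
\nu(\partial B_\rho)=0,\qquad \|v-\sigma\|^2_{H^1(\partial B_\rho)}\le2\tau,
\]
and a subsequence of $v_n$ is bounded in $H^1(\partial B_\rho)$. Along it, the traces
converge uniformly and in $H^{1/2}(\partial B_\rho)$.

Let $f_n$ solve $\Delta f_n=f_n$ in $B_\rho$ with boundary values $v_n-\sigma$. It
minimizes the $H^1$ norm for these boundary values and obeys the maximum principle.
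So for large $n$,
\[
\|f_n\|^2_{H^1(B_\rho)}+\|f_n\|^2_{L^\infty(B_\rho)}\le C\tau ,
\]
with $C$ independent of $\rho$. Define $\tilde v_n=(\tilde a_n,\tilde b_n)$ to be $v_n$
outside $B_\rho$. Inside $B_\rho$, define it by normalizing the two components of
$\sigma+f_n$ to unit length. Then $\tilde v_n\in X$ and
$\|\tilde v_n-\sigma\|^2_{H^1(B_\rho)}\le C\tau$. By Step 1 and $\deg a=0$,
\[
\int_{B_\rho}\omega(a_n)\to\int_{B_\rho}\omega(a)
=-\int_{\R^2\setminus B_\rho}\omega(a)=O(\tau).
\]
The integers $\deg\tilde a_n$ and $\deg a_n$ thus differ by $O(\tau)$, so they are
equal. The same holds for $b_n$, and hence $\tilde v_n\in X_*$. By lower
semicontinuity,
\[
I_h\le\liminf_nJ_h(\tilde v_n)\le I_h-\int_{B_\rho}j_h(v)+C\tau
\le I_h-J_h(v)+C\tau .
\]
This is false for small $\tau$.

{\bf Step 4. Both degrees are nonzero.} Since $J_h$ is a quadratic form in $v-\sigma$,
\begin{equation}\label{quad}
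J_h(v_n)=J_h(v)+J_h(\sigma+v_n-v)+o(1).
\end{equation}
Suppose that exactly one degree of $v$ vanishes, say $\deg a\ne0=\deg b$. Then
$J_h(v)\ge4\pi$ by \eqref{low1}. By \eqref{low1} with the components exchanged, and by
\eqref{split},
\[
J_h(\sigma+v_n-v)\ge\tfrac12\|\nabla(b_n-b)\|_2^2\ge4\pi-o(1).
\]
Now \eqref{quad} gives $I_h\ge8\pi$, a contradiction.

Hence $v\in X_*$. By \eqref{quad}, $J_h(v)=I_h$ and $J_h(\sigma+v_n-v)\to0$. For $h=1$
this is strong convergence in $H^1$, by \eqref{coerc}. \qed

\subsection{Proof of Proposition \ref{prop:per}}

We find local minimizers by the method of Kohn--Sternberg \cite{KS}. Let $\cM$ be the
set of minimizers of $J_1$ in $X_*$. Let $\cM_0$ consist of those $v\in\cM$ for which
$y\mapsto\int_{B_1(y)}|v-\sigma|^2$ attains its maximum at $y=0$. Every element of
$\cM$ has a translate in $\cM_0$.

The set $\cM_0$ is compact in $\sigma+H^1$. Indeed, it is closed, and by Proposition
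\ref{prop:min} any sequence in it has a subsequence that converges after translations.
These translations are bounded. Otherwise the integrals over $B_1(0)$ would tend to
zero along a subsequence, while the maxima stay bounded below.

\begin{Lemma}[Isolation of the minimizers]\label{lem:iso}
There is $r_0>0$ such that every $v\in X$ with $J_1(v)\le I_1$ and
$\dist_{L^2}(v,\cM_0)\le r_0$ belongs to $\cM$.
\end{Lemma}
{\it Proof:} Otherwise there are $v_n\in X\setminus\cM$ with $J_1(v_n)\le I_1$ which
converge in $L^2$ to some $v_*\in\cM_0$. They converge weakly in $H^1$, and since
$J_1(v_n)\le J_1(v_*)$, they converge strongly. By (D1), $v_n\in X_*$ for large $n$.
Then $v_n\in\cM$, a contradiction. \qed

It suffices to take arbitrary sequences $\Lambda_n\to\infty$ and $L_n\to\infty$, and to
find the required critical points along a subsequence. Write $D_n=D_{L_n}$ and
$\mathcal J_n=J_{\Lambda_n,L_n}$. For an $L_n$-periodic map $v$ put
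\[
d_n(v)=\min\big\{\|v(\cdot+y)-v_*\|_{L^2(D_n)}:\ y\in\R^2,\ v_*\in\cM_0\big\}.
\]
This function is $1$-Lipschitz in $L^2(D_n)$. So the set $K_n=\{d_n\le r_0\}$ is weakly
closed in the periodic space $H^1$.

Fix an element of $\cM_0$. By (D1) it is the $H^1$ limit of maps in $X$ that equal
$\sigma$ outside a compact subset of $D_n$. For large $n$ their periodic extensions lie
in $K_n$, and their energies $\mathcal J_n$ tend to $I_1$. By \eqref{coerc} and the
direct method, $\mathcal J_n$ has a minimizer $v_n$ in $K_n$, and
\begin{equation}\label{limsup}
\limsup_n\mathcal J_n(v_n)\le I_1 .
\end{equation}

Translate $v_n$ so that $\|v_n-v_{*,n}\|_{L^2(D_n)}\le r_0$ with $v_{*,n}\in\cM_0$.
Along a subsequence, $v_{*,n}\to v_*\in\cM_0$ and
\begin{equation}\label{conv}
\mathbf 1_{D_n}\,(v_n-\sigma,\nabla v_n)\rightharpoonup(v-\sigma,\nabla v)
\quad\text{in }L^2(\R^2)
\end{equation}
for some $v=(a,b)\in\sigma+H^1$. Since $\int_{D_n}P(v_n)\le C/\Lambda_n$, we have
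$v\in X$. Lower semicontinuity gives $J_1(v)\le I_1$ and $\|v-v_*\|_2\le r_0$. By Lemma
\ref{lem:iso}, $v\in\cM$, so $J_1(v)=I_1$. The form $j_1$ is positive definite and
$P\ge0$. Therefore \eqref{limsup} implies that the convergence in \eqref{conv} is strong
and that $\mathcal J_n(v_n)\to I_1\in(4\pi,8\pi)$.

Choose $y$ with $v(\cdot+y)\in\cM_0$. Then
\[
d_n(v_n)\le\|v_n-v\|_{L^2(D_n+y)}\to0 .
\]
Here the part of $D_n+y$ outside $D_n$ contributes $o(1)$. By periodicity it corresponds
to a subset of $D_n$ within distance $|y|$ of $\partial D_n$, and there the $L^2$ norm
of $v_n-\sigma$ tends to zero by the strong convergence. So for large $n$ the map $v_n$
is an interior point of $K_n$, and it is a critical point of $\mathcal J_n$.

Finally, $|a-e_3|>1$ on a set of positive measure. Otherwise normalizing
$e_3+t(a-e_3)$, $0\le t\le1$, would deform $a$ to a constant continuously in $H^1$,
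although $\deg a\ne0$. The strong convergence in \eqref{conv} now gives
$\|v_n-\sigma\|_{L^\infty}\ge1$ for large $n$. \qed

\end{document}
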